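\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=2cm]{geometry}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\g{\mathfrak{g}}
\def\U{\mathcal{U}}
\def\B{\mathcal{B}}
\def\K{\mathcal{K}}
\def\Fl{\mathrm{Fl}}
\def\ord{\mathrm{ord}}
\def\ad{\mathrm{ad}}
\def\Ad{\mathrm{Ad}}
\def\Ind{\mathrm{Ind}}
\def\Res{\mathrm{Res}}
\def\Ext{\mathrm{Ext}}
\def\IC{\mathrm{IC}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\title{Betti and Hodge numbers of equivalued affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Betti and Hodge numbers of the affine Springer fiber of any equivalued regular semisimple element, for every semisimple group and every parahoric subgroup. These fibers are paved by affine bundles over Hessenberg varieties, whose cohomology need not be spanned by algebraic cycles. We characterize the Hodge polynomials of the Hessenberg varieties by three conditions of Kazhdan--Lusztig type, which involve only two explicit sums over a Weyl group, and we solve these conditions by a finite elimination. We also obtain the character of the centralizer on the cohomology, and a numerical test for the presence of classes which are not of Tate type.
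\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\textbf{1.1.}} Let $G\neq 1$ be a simply connected semisimple group over $\C$, with Lie algebra $\g$, maximal torus $T$ and root system $\Phi$. Put $F=\C((t))$ and $\mathfrak{a}=X_*(T)\otimes\R$. The affine roots are the functions $\alpha+k$ on $\mathfrak{a}$, with $\alpha\in\Phi$ and $k\in\Z$, and $W_{\mathrm{aff}}$ is the affine Weyl group. A point $y\in\mathfrak{a}$ defines a grading of $\g[t^{\pm1}]$, in which $t^k$ times the weight space of $\alpha\in\Phi\cup\{0\}$ has degree $\alpha(y)+k$. Let $\g_{y,\geq r}\subset\g(F)$ be the completed sum of the components of degree $\geq r$, let $G_y$ be the parahoric subgroup with Lie algebra $\g_{y,\geq0}$, and set $\Fl_y=G(F)/G_y$. The affine Springer fiber of a regular semisimple element $\gamma\in\g(F)$ is
$$\Fl_y(\gamma)=\{gG_y\in\Fl_y\;|\;\Ad(g^{-1})\gamma\in\g_{y,\geq0}\}.$$
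It is a projective variety when $\gamma$ is elliptic \cite{KL}. One calls $\gamma$ \textit{equivalued} of valuation $\nu$ if all the nonzero eigenvalues of $\ad(\gamma)$ have valuation $\nu$. This includes the homogeneous elements of \cite{OY}. Goresky, Kottwitz and MacPherson proved that the cohomology of an equivalued fiber is pure \cite{GKM}. Our purpose is to determine its Betti numbers, in all types.

If $X$ is a projective variety with pure cohomology and $a$ is an automorphism of $X$, we write
$$E(X;a)=\sum_{p,q}\mathrm{tr}\big(a\,|\,H^{p,q}(X)\big)\,v^{p+q}u^{p-q}.$$
For $a=1$ and $u=1$ this is the Poincar\'e polynomial.

\vspace{.15in}

\paragraph{\textbf{1.2.}} We begin with a finite-dimensional problem. Let $\theta$ be an automorphism of $G$ with $\theta^m=1$, let $\zeta=e^{2\pi i/m}$, and let $\g_j$ be the $\zeta^j$-eigenspace of $\theta$. Put
$$H=(G^\theta)^\circ,\qquad V=\g_1.$$
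Fix a maximal torus and a Borel subgroup $T_H\subset B$ of $H$. Let $W$ be the Weyl group of $H$ and $\ell$ its length function. For $\lambda\in X_*(T_H)\otimes\R$ and $c\in\R$, let $V^{\lambda\geq c}$ be the sum of the weight spaces of $V$ whose weight $\omega$ satisfies $\omega(\lambda)\geq c$. We denote by $\U$ the finite set of subspaces $V^{\lambda\geq c}$ with $\lambda$ dominant. The stabilizer $P_U$ of $U\in\U$ is a parabolic subgroup containing $B$, with Weyl group $W_U=\{w\in W\;|\;wU=U\}$.

Assume that $V$ contains an element $s$ which is regular semisimple in $\g$, and let $A$ be its stabilizer in $H$. The \textit{Hessenberg variety}
$$X_U=\{gP_U\in H/P_U\;|\;g^{-1}s\in U\}$$
is either empty or smooth and projective of dimension $n_U=\dim H/P_U-\dim V/U$. Fix $a\in A$ and set
$$h_U(v,u)=v^{-n_U}E(X_U;a).$$

\vspace{.05in}

\noindent
\textit{Two sums over $W$.} For a standard parabolic subgroup $W'\subset W$ with longest element $w'$, put $[W']=\sum_{w\in W'}v^{2\ell(w)-\ell(w')}$. For subspaces $U,U'$ put $\partial(U,U')=\dim(U+U')-\dim(U\cap U')$. The first sum is
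\begin{equation}\label{E:Gamma}
\Gamma_{U,U'}(v)=\frac{1}{[W_U][W_{U'}]}\sum_{w\in W}v^{\partial(U,wU')-2\ell(w)},\qquad U,U'\in\U.
\end{equation}
The second is
\begin{equation}\label{E:chi}
\sum_{w\in W/W_U}w\left(\prod_{\alpha}\frac{1-qe^{-\alpha}}{1-e^{-\alpha}}\;\prod_{\omega}\frac{1-e^{-\omega}}{1-qe^{-\omega}}\right),
\end{equation}
where $\alpha$ runs over the weights of $\mathrm{Lie}\,H/\mathrm{Lie}\,P_U$ and $\omega$ over those of $V/U$, with multiplicities. This is a power series in $q$ whose coefficients are virtual characters of $H$. We denote by $\chi_U(q)$ its value at $a$, and we put
$$\widetilde\chi_U(u)=(-u)^{-n_U}\chi_U(u^2).$$
Finally, $\ord$ stands for the order of vanishing at $v=0$, with $\ord(0)=\infty$.

\begin{theo}\label{T:1}
The family $(h_U)_{U\in\U}$ is the only family in $\C[v^{\pm1},u^{\pm1}]$ with the following properties:
\begin{enumerate}
\item[i)] $h_U(v^{-1},u)=h_U(v,u)$ for all $U$;
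\item[ii)] $h_U(-u,u)=\widetilde\chi_U(u)$ for all $U$;
\item[iii)] for every family $(c_U)_{U\in\U}$ in $\Q[v^{\pm1}]$,
$$2\,\ord\Big(\sum_Uc_Uh_U\Big)\;\geq\;\ord\Big(\sum_{U,U'}c_Uc_{U'}\Gamma_{U,U'}\Big).$$
\end{enumerate}
\end{theo}

Properties i) and ii) come from the hard Lefschetz and Riemann--Roch theorems. Property iii) replaces the weak Lefschetz theorem, which does not apply because the vector bundle defining $X_U$ is in general not ample.

\vspace{.15in}

\paragraph{\textbf{1.3.}} These conditions can be solved by linear algebra. The matrix $\Gamma$ defines a symmetric bilinear form $(\;,\;)$ on the free $\Q[v^{\pm1}]$-module with basis $[U]$, $U\in\U$. Let $M$ be the quotient of this module by the radical of the form. We will see that $(f,f)\neq0$ for every nonzero $f\in M$, and we put $\delta(f)=-\frac12\ord(f,f)$.

\vspace{.05in}

\noindent
\textit{The elimination.} Start from the list $f_1,f_2,\ldots$ of all the $[U]$, and repeat the following step. Put $\delta_i=\delta(f_i)$, and form the rational matrix whose $(i,j)$ entry is the coefficient of $v^{-\delta_i-\delta_j}$ in the expansion of $(f_i,f_j)$ at $v=0$. If it is invertible, stop. Otherwise choose a nonzero vector $(\kappa_i)$ in its kernel, and among the indices with $\kappa_i\neq0$ choose one, say $j$, with $\delta_j$ maximal. Replace $f_j$ by
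\begin{equation}\label{E:step}
\sum_{i:\,\kappa_i\neq0}\kappa_i\,(v+v^{-1})^{\delta_j-\delta_i}f_i,
\end{equation}
and remove this element from the list if it is zero.

\begin{theo}\label{T:2}
The elimination terminates. Write the final list as $f_i=\sum_UC_{i,U}(v)[U]$, and put $\eta_i(u)=\sum_UC_{i,U}(-u)\widetilde\chi_U(u)$. Then the matrix $C\,\Gamma\,{}^tC$ is invertible over $\Q(v)$, and the column vectors $h=(h_U)$ and $\eta=(\eta_i)$ satisfy
\begin{equation}\label{E:main}
h(v,u)=\Gamma(v)\;{}^tC(v)\,\big(C(v)\,\Gamma(v)\;{}^tC(v)\big)^{-1}\,\eta(u).
\end{equation}
\end{theo}

For $a=1$ the only input is the list of roots of $H$ and weights of $V$. In particular, no classification of nilpotent orbits or of local systems is required.

\vspace{.05in}

\noindent
\textit{Example.} Take $G=SL_3$ and $m=1$, and let $U\in\U$ be the hyperplane which omits the lowest root. Then
$$\Gamma_{V,V}=(1+2v^2+2v^4+v^6)^{-1},\qquad\Gamma_{U,V}=v^{-2},\qquad\Gamma_{U,U}=v^{-4}+2v^{-2}+3.$$
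The element $f=[U]-(v+v^{-1})^2[V]$ has $(f,f)=1+O(v)$. By i) and iii), $h_U-(v+v^{-1})^2h_V$ does not depend on $v$. As $h_V=1$ and $\chi_U=1+4q+q^2$, property ii) gives $h_U=v^{-2}+4+v^2$. This is as expected, since $X_U$ is a del Pezzo surface of degree six.

\vspace{.15in}

\paragraph{\textbf{1.4.}} Now let $\gamma$ be equivalued of valuation $\nu=d/m>0$, with $\gcd(d,m)=1$. Let $\rho^\vee$ be half the sum of the positive coroots. We take $\theta=\Ad\,\rho^\vee(\zeta)$ and $T_H=T$, so that $\g$ is graded by height modulo $m$, and we put $x=\nu\rho^\vee$. After conjugation by $G(F)$ we may assume that $\gamma\in\g_{x,\geq\nu}$ and that its component of degree $\nu$, evaluated at $t=1$, is a regular semisimple element $s\in V$ (Lemma~\ref{L:normal}). If $\gamma$ is equal to its component of degree $\nu$, then $A$ acts on $\Fl_y(\gamma)$ and we allow any $a\in A$. Otherwise we take $a=1$.

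The $G_x$-orbits in $\Fl_y$ are indexed by the points $z\in W_{\mathrm{aff}}\cdot y$ such that $z-x$ is dominant for $H$. For such a point let $W(z)$ be the stabilizer of $z-x$ in $W$, and put
$$U(z)=V^{z-x\geq-\nu},$$
$$D(z)=\#\{\beta\;|\;0\leq\beta(x)<\nu,\ \beta(z)<0\}+\#\{\beta\;|\;0<\beta(x)\leq\nu,\ \beta(z)<0\},$$
where $\beta$ runs over the affine roots.

\begin{theo}\label{T:3}
Let $\Xi\subset\Fl_y$ be a closed union of finitely many $G_x$-orbits. Then
\begin{equation}\label{E:affine}
E\big(\Fl_y(\gamma)\cap\Xi;\,a\big)=\sum_{z}v^{D(z)}\,\frac{[W_{U(z)}]}{[W(z)]}\;h_{U(z)}(v,u),
\end{equation}
where $z$ runs over the orbits in $\Xi$ and $h$ is given by \eqref{E:main}. If $\gamma$ is elliptic, the sum over all orbits has finitely many nonzero terms and equals $E(\Fl_y(\gamma);a)$.
\end{theo}

The truncation by $\Xi$ is only needed when $\gamma$ is not elliptic, in which case $\Fl_y(\gamma)$ is not of finite type. Let us say that the cohomology of $\Fl_y(\gamma)$ is \textit{of Tate type} if $H^{p,q}(\Fl_y(\gamma)\cap\Xi)=0$ for all $\Xi$ and all $p\neq q$.

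\begin{cor}\label{C:1}
Fix $G$ and $m$, and take $a=1$. If all the $\eta_i(u)$ are constant, then every equivalued affine Springer fiber whose valuation has denominator $m$ has cohomology of Tate type. If some $\eta_i(u)$ is not constant, then none of these fibers has cohomology of Tate type once the valuation is large enough.
\end{cor}

\noindent
\textit{Example.} Take $G=Sp_6$, $\nu=1/2$ and $G_y$ an Iwahori subgroup. Then $H=GL_3$, and $s$ is a pair of plane conics in general position. The orbits which meet the fiber contribute affine bundles over the flag variety of the plane (once), a $\mathbb{P}^1$-bundle over a conic (twice), a conic (twice), the Poncelet elliptic curve (once) and a set of four points (six times). Formula \eqref{E:affine} reads
$$E(\Fl_y(\gamma);1)=1+4v^2+9v^4+(u+u^{-1})v^5+30v^6.$$

\vspace{.05in}

Betti numbers of affine Springer fibers have mostly been obtained from pavings by affine spaces, as in the work of Lusztig--Smelt \cite{LS} and Hikita \cite{Hi} in type $A$, and of Sommers \cite{So} when $m$ is the Coxeter number. For $GL_n$, Kivinen and Tsai \cite{KT} computed the weight polynomials for all tamely ramified elements. In other types such pavings need not exist. Bernstein and Kazhdan found the elliptic curve of the above example (see the appendix to \cite{KL}), and Hales \cite{Ha} found hyperelliptic curves in orbital integrals for classical groups. Oblomkov and Yun \cite{OY} described the monodromy invariant part of the cohomology of a homogeneous elliptic fiber in terms of a simple module over a Cherednik algebra, and worked out the whole fiber in examples of low rank. Tsai \cite{Ts} reduced arbitrary affine Springer fibers to varieties of Hessenberg type, whose invariants were left undetermined. To our knowledge, no formula for the whole cohomology was available in general type.

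\vspace{.15in}

\paragraph{\textbf{1.5.}} The variety $X_U$ is a fiber of a proper map $H\times^{P_U}U\to V$. Each simple summand of the direct image contributes to $H^*(X_U)$ in a single degree, so its contribution can be read off from Euler characteristics. It is therefore enough to separate the simple summands from one another. This is done in Sections~2 and 3, which adapt to our setting the results of Lusztig \cite{Lu} and Lusztig--Yun \cite{LY} on graded Lie algebras. These two sections contain no essentially new idea, but we include the proofs, which are short in the case we need. The same sheaves occur in Vasserot's work \cite{Va}. The use of the Fourier transform to study general fibers follows Chen, Vilonen and Xue \cite{CVX}, who treated certain Hessenberg varieties of the pair $(SL_n,SO_n)$, and Nakajima \cite{Na}, who treated quiver Grassmannians.

Section~4 deals with the Hodge structure of the fibers. Theorems~\ref{T:1} and \ref{T:2} are deduced in Section~5, and Theorem~\ref{T:3} and its corollary in Section~6. Section~7 discusses the scope of the results.

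\section{Hessenberg sheaves}

\paragraph{\textbf{2.1.}} In Sections~2 and 3 we allow $G$ to be any connected reductive group, and we do not assume that $V$ contains a regular semisimple element. We call $(H,V)$ a \textit{graded pair}. An invariant form identifies $V^*$ with $\g_{-1}$, so $(H,V^*)$ is again a graded pair.

An element of $V$ is nilpotent if and only if the closure of its $H$-orbit contains $0$. There are finitely many nilpotent orbits, and every nonzero nilpotent $e\in V$ belongs to an $\mathfrak{sl}_2$-triple whose other two elements lie in $\g_0$ and $\g_{-1}$ (see \cite{Vi}, \cite{LY}). Let $O$ be the orbit of $e$. After conjugation, the semisimple element of the triple is the derivative of a cocharacter $\mu$ of $T_H$. Let $P=LR$ be the parabolic subgroup of $H$ with Lie algebra $\g_0^{\mu\geq0}$, where $L$ is the centralizer of $\mu$ and $R$ is the unipotent radical. Put
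$$Y=V^{\mu\geq2},\qquad Z=V^{\mu=2},$$
and let $p:Y\to Z$ be the projection.

\begin{lem}\label{L:sl2} With this notation:
\begin{enumerate}
\item[i)] $(L,Z)$ is a graded pair, the orbit $Le$ is open in $Z$, and $p^{-1}(Le)=Pe$.
\item[ii)] The stabilizers of $e$ in $L$ and in $H$ have the same group of components. The map $\varpi:H\times^PY\to V$ is proper with image $\overline O$, and is an isomorphism over $O$.
\item[iii)] If $Z=V$, there is a homogeneous polynomial $\Delta$ of degree $2\dim V$ on $V$ such that $\Delta(e)\neq0$ and $\Delta(g\xi)=\det(g|V)^2\Delta(\xi)$ for all $g\in H$, $\xi\in V$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\mathfrak{l}_n=\g_n^{\mu=2n}$ for $n\in\Z$. The sum of the $\mathfrak{l}_n$ is the fixed subalgebra of the finite order automorphism $\theta^{-1}\circ\Ad\,\mu(e^{\pi i/m})$, hence is reductive. Reducing its grading modulo a large integer, we see that $(L,Z)$ is a graded pair.

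By the representation theory of $\mathfrak{sl}_2$, the map $\ad(e):\g_0^{\mu=j}\to V^{\mu=j+2}$ is onto for $j\geq0$. So $Le$ is open in $Z$, and $Re$ is open in $e+V^{\mu>2}$. As $R$ is unipotent, $Re$ is also closed. This proves i).

The centralizer of $e$ in $G$ lies in the Jacobson--Morozov parabolic subgroup, so the stabilizer $H_e$ lies in $P$. Applying $p$ we get $H_e=L_e\ltimes R_e$, and $R_e$ is connected. The dense open subset $H\times^PPe$ of $H\times^PY$ is thus mapped isomorphically onto $O$. Its complement is $H$-stable and of smaller dimension, so its image misses $O$. This proves ii).

For $\xi\in Z$ let $\Delta(\xi)$ be the determinant of $\ad(\xi)^2:\mathfrak{l}_{-1}\to\mathfrak{l}_1$ in fixed bases. Since $\mathfrak{l}_{-1}\simeq Z^*$, this polynomial has the required properties for $g\in L$. If $Z=V$, then $\g_0^{\mu=j}$ acts by zero on $V$ for $j\neq0$. Hence $H$ and $L$ have the same image in $GL(V)$, and iii) follows.
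\end{proof}

\paragraph{\textbf{2.2.}} We work in equivariant constructible derived categories with complex coefficients. For $U\in\U$ put $Y_U=H\times^{P_U}U$, let $\pi_U:Y_U\to V$ be the action map, and set
$$K_U=\pi_{U*}\C[\dim Y_U].$$
By the decomposition theorem \cite{BBD}, $K_U$ is a direct sum of shifted simple perverse sheaves. Let $\B=\B(H,V)$ be the set of simple perverse sheaves which occur in some $K_U$. Let $\K=\K(H,V)$ be the free $\Z[v^{\pm1}]$-module with basis $\B$. A direct sum $K$ of shifts of elements of $\B$ has a class $[K]\in\K$, with the convention $[K[-1]]=v[K]$.

We will use the following observation several times. Let $\lambda$ be arbitrary, and let $Q$ be a parabolic subgroup stabilizing $V^{\lambda\geq c}$. Then $V^{\lambda\geq c}$ is $W$-conjugate to some $U\in\U$, and $H\times^QV^{\lambda\geq c}$ is a bundle of flag varieties over $Y_U$. So the direct image on $V$ of its constant sheaf is a sum of shifts of $K_U$.

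In the notation of Section~2.1, define
$$\Res:D_H(V)\to D_L(Z),\quad K\mapsto p_!(K|_Y),\qquad\qquad\Ind:D_L(Z)\to D_H(V),\quad K\mapsto\varpi_*\widetilde K[\dim O-\dim Z].$$
Here $\widetilde K$ is the $H$-equivariant complex on $H\times^PY$ whose restriction to $Y$ is $p^*K$.

\begin{lem}\label{L:indres} The two functors have the following properties:
\begin{enumerate}
\item[i)] For each complex $K_{U'}$ attached to $(L,Z)$, the complex $\Ind(K_{U'})$ is a sum of shifts of some $K_U$.
\item[ii)] For $b\in\B(H,V)$, the simple constituents of the perverse cohomology sheaves of $\Res(b)$ belong to $\B(L,Z)$.
\end{enumerate}
\end{lem}

\begin{proof}
i) Write $U'=Z^{\lambda\geq c}$. Up to a shift, $\Ind(K_{U'})$ is the direct image of the constant sheaf on $H\times^{P_{U'}R}(U'\oplus V^{\mu>2})$. For $n\gg0$ we have $U'\oplus V^{\mu>2}=V^{n\mu+\lambda\geq2n+c}$, so the above observation applies.

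ii) Let $b$ occur in $K_U$. By base change, a shift of $\Res(b)$ is a direct summand of the direct image with compact supports of the constant sheaf under
$$\{(gB,\xi)\in H/B\times Y\;|\;\xi\in gU\}\longrightarrow Z,\qquad(gB,\xi)\mapsto p(\xi).$$
Stratify the source according to the $P$-orbit of $gB$, and put $B_w=wBw^{-1}$. On the stratum attached to $wB$, the map factors as
$$P\times^{P\cap B_w}(Y\cap wU)\longrightarrow L\times^{L\cap B_w}(Z\cap wU)\longrightarrow Z.$$
As $wU$ is $T_H$-stable, $p$ maps $Y\cap wU$ onto $Z\cap wU$, and the first arrow is a bundle of affine spaces. Moreover $L\cap B_w$ is a Borel subgroup of $L$, and $Z\cap wU$ has the form $Z^{\lambda\geq c}$. Hence the direct image is a successive extension of shifts of complexes $K_{U'}$ attached to $(L,Z)$.
\end{proof}

\paragraph{\textbf{2.3.}} We can now isolate the simple summands.

\begin{prop}\label{P:span}
The classes $[K_U]$, $U\in\U$, generate the $\Z[v^{\pm1}]$-module $\K$.
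\end{prop}

\begin{proof}
Let $\K'$ be the submodule they generate. We argue by induction on $\dim V$, the case $V=0$ being clear. Let $b$ occur in $K_U$, with $U=V^{\lambda\geq c}$.

Define a number $c_0$ as follows. If $V$ contains an element which is not nilpotent, put $c_0=0$. Otherwise let $c_0$ be the mean of the eigenvalues of $\lambda$ on $V$. The first case occurs exactly when $\C[V]^H\neq\C$, a condition which is the same for $V$ and $V^*$. So passing to $V^*$ changes $c_0$ into $-c_0$.

After decreasing $c$ slightly, which does not change $U$, we may assume that $c\neq c_0$ and that $c$ is not an eigenvalue of $\lambda$. Then $U^\perp=(V^*)^{\lambda\geq-c}$. The Fourier transform preserves simple monodromic perverse sheaves and sends $K_U$ to $K_{U^\perp}$ (see \cite{Br}). It therefore identifies the modules $\K'\subset\K$ attached to $V$ and to $V^*$. Replacing $V$ by $V^*$ if necessary, we may assume that $c>c_0$.

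We claim that every nonzero $e\in H\cdot U$ is nilpotent, and that the associated space $Z$ differs from $V$. In the first case $U\subset V^{\lambda>0}$ consists of nilpotent elements. So does $Z$, whence $Z\neq V$. In the second case $e$ is nilpotent by assumption. Suppose that $Z=V$, and write the polynomial $\Delta$ of Lemma~\ref{L:sl2} in a basis of weight vectors. The $2\dim V$ basis vectors involved in any of its monomials have $\lambda$-eigenvalues of mean $c_0<c$, so they cannot all lie in $U$. Thus $\Delta$ vanishes on $U$, hence on $H\cdot U$, which contradicts $\Delta(e)\neq0$. The claim is proved.

We now show that every $b\in\B$ supported in $H\cdot U$ lies in $\K'$. Since there are finitely many nilpotent orbits, $b=\IC(O,\mathcal{E})$ for an orbit $O$ and an irreducible equivariant local system $\mathcal{E}$. We use a second induction, on $\dim O$. If $O=\{0\}$ then $b=K_{\{0\}}$.

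Let $O\neq\{0\}$. By Lemma~\ref{L:sl2} there is an irreducible $L$-equivariant local system $\mathcal{E}'$ on $Le$ with $p^*\mathcal{E}'=\mathcal{E}|_{Pe}$, and the restriction of $\Res(b)$ to $Le$ is a shift of $\mathcal{E}'$. By Lemma~\ref{L:indres}~ii), $b'=\IC(Le,\mathcal{E}')$ belongs to $\B(L,Z)$. By Lemma~\ref{L:indres}~i), $\Ind(b')$ is a sum of shifts of elements of $\B$. As $\dim Z<\dim V$, the first induction hypothesis and the same lemma give $[\Ind(b')]\in\K'$.

Finally, by Lemma~\ref{L:sl2}~ii), $\Ind(b')$ is the direct sum of $b$ and of shifted simple sheaves supported in $\overline O\setminus O$. The latter lie in $\K'$ by the second induction hypothesis. Hence $b\in\K'$.
\end{proof}

\section{The scalar product}

\paragraph{\textbf{3.1.}} Let $f\mapsto\overline f$ be the involution of $\K$ which fixes $\B$ and sends $v$ to $v^{-1}$. By the relative hard Lefschetz theorem \cite{BBD}, it fixes every $[K_U]$. Let $r$ be the rank of $H$. For $b,b'\in\B$ put
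\begin{equation}\label{E:pairing}
(b,b')=(1-v^2)^r\sum_i\dim\Ext^i_{D_H(V)}(b,b')\,v^i,
\end{equation}
and extend this to a $\Z[v^{\pm1}]$-bilinear form on $\K$ with values in $\Z((v))$. Since $b,b'$ are simple perverse sheaves,
\begin{equation}\label{E:ortho}
(b,b')\in\delta_{b,b'}+v\Z[[v]].
\end{equation}
Consequently, for $f=\sum_bf_b\,b$ with $f_b\in\Q[v^{\pm1}]$, we have
\begin{equation}\label{E:ord}
\ord(f,f)=2\min_b\ord(f_b).
\end{equation}
In particular the form is nondegenerate.

\begin{prop}\label{P:gram}
For all $U,U'\in\U$ we have $([K_U],[K_{U'}])=\Gamma_{U,U'}$.
\end{prop}

\begin{proof}
Put $N=\dim H/B$. Define $K^B_U$ as we defined $K_U$, with $H\times^BU$ in place of $Y_U$, so that $[K^B_U]=[W_U][K_U]$. This class is fixed by the involution. Hence \eqref{E:pairing} remains valid with $K^B_U,K^B_{U'}$ in place of $b,b'$.

By the equivariant form of \cite[Lemma 8.6.1]{CG}, $\Ext^i(K^B_U,K^B_{U'})$ is the equivariant Borel--Moore homology, in degree $2N+\dim U+\dim U'-i$, of
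$$S=\{(gB,g'B,\xi)\;|\;\xi\in gU\cap g'U'\}.$$
The relative position of $gB$ and $g'B$ stratifies $S$ by the smooth varieties
$$S_w=H\times^{B\cap B_w}(U\cap wU'),\qquad\dim S_w=N+\ell(w)+\dim(U\cap wU').$$
The equivariant cohomology of $S_w$ is $H^*_{T_H}(pt)$, which is concentrated in even degrees. So the long exact sequences of the stratification split, and $S_w$ contributes to the series $\sum_i\dim\Ext^i\,v^i$ the term
$$\frac{v^{2N+\dim U+\dim U'-2\dim S_w}}{(1-v^2)^r}=\frac{v^{\partial(U,wU')-2\ell(w)}}{(1-v^2)^r}.$$
It remains to sum over $w$ and to divide by $[W_U][W_{U'}]$.
\end{proof}

\paragraph{\textbf{3.2.}} Put $\Lambda=\Q[v+v^{-1}]$.

\begin{cor}\label{C:M}
The map $[U]\mapsto[K_U]$ induces an isometry $M\simeq\K\otimes\Q$. It identifies the $\Lambda$-submodule $M^+$ generated by the $[U]$ with $\bigoplus_{b\in\B}\Lambda\,b$.
\end{cor}

\begin{proof}
The map from the free module on $\U$ to $\K\otimes\Q$ is onto by Proposition~\ref{P:span}, and it preserves the forms by Proposition~\ref{P:gram}. As the form on $\K$ is nondegenerate, its kernel is the radical.

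Each $[K_U]$ is fixed by the involution, so it lies in $\bigoplus\Lambda\,b$. Conversely, if $b=\sum_Uc_U[K_U]$, then also $b=\sum_U\frac12(c_U+\overline{c_U})[K_U]$.
\end{proof}

\section{Regular semisimple fibers}

\paragraph{\textbf{4.1.}} We return to the hypotheses of Section~1.2. Let $V^{rs}\subset V$ be the open set of elements which are regular semisimple in $\g$. Note that $X_U=\pi_U^{-1}(s)$. The next lemma is due to Goresky, Kottwitz and MacPherson \cite{GKM}.

\begin{lem}\label{L:smooth}
The map $\pi_U$ is smooth over $V^{rs}$.
\end{lem}

\begin{proof}
Write $U=V^{\lambda\geq c}$. If $c>0$, then $U$ consists of nilpotent elements and $\pi_U^{-1}(V^{rs})$ is empty. Let $c\leq0$ and $s'\in U\cap V^{rs}$. The image of the differential of $\pi_U$ at $(1,s')$ is $U+[\g_0,s']$. Its annihilator in $\g_{-1}$ consists of the $\xi\in U^\perp$ with $[\xi,s']=0$. Such a $\xi$ lies in $\g^{\lambda>0}$, so it is nilpotent. It also lies in a Cartan subalgebra, so it is zero.
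\end{proof}

\begin{prop}\label{P:stalk}
There is a $\Z[v^{\pm1}]$-linear map $\mathbf{h}:\K\to\C[v^{\pm1},u^{\pm1}]$ such that $\mathbf{h}([K_U])=h_U$ for all $U\in\U$ and $\mathbf{h}(b)\in\C[u^{\pm1}]$ for all $b\in\B$.
\end{prop}

\begin{proof}
By Lemma~\ref{L:smooth}, the cohomology sheaves of $K_U$ are locally constant on $V^{rs}$. The same then holds for every $b\in\B$. As $b$ is perverse, its stalk at $s$ is concentrated in degree $-\dim V$. On the other hand,
$$\mathcal{H}^{i-\dim V}(K_U)_s=H^{n_U+i}(X_U).$$
So a direct summand $b[-i]$ of $K_U$ cuts out a subspace of $H^{n_U+i}(X_U)$, and contributes to no other degree.

Next, consider a morphism $K_U\to K_{U'}[j]$ in $D_H(V)$. We claim that the induced map $H^*(X_U)\to H^*(X_{U'})$ commutes with $A$ and preserves the grading by $p-q$. The first assertion follows from equivariance. For the second, forget the equivariance. The morphism is then convolution with a Borel--Moore class on $Y_U\times_VY_{U'}$ (see \cite[\S8.6]{CG}). This variety is an $H$-equivariant bundle over $H/P_U$, which is trivial over each Schubert cell. Its fiber is stratified by vector bundles over the Schubert cells of $H/P_{U'}$. So it is paved by affine spaces, and its Borel--Moore homology is spanned by algebraic cycles. A cycle acts on the stalks at $s$ through its Gysin restriction along $\{s\}\hookrightarrow V$, which is an algebraic cycle on $X_U\times X_{U'}$. Such a correspondence sends $H^{p,q}$ to $H^{p+k,q+k}$ for some $k$. This proves the claim.

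Choose decompositions $K_U\simeq\bigoplus_{b,i}b[-i]^{\oplus m(U,b,i)}$. By the claim, applied to the projectors, each summand $b[-i]$ cuts out a subspace which is $A$-stable and graded by $p-q$. Two summands with the same $b$, possibly in different $K_U$, are identified with each other by morphisms of the above kind. The two subspaces are therefore isomorphic as $A$-modules graded by $p-q$. Let $\mathbf{h}(b)\in\C[u^{\pm1}]$ be the graded trace of $a$ on any of them. Then
$$h_U=\sum_{b,i}m(U,b,i)\,v^i\,\mathbf{h}(b),$$
as required.
\end{proof}

\paragraph{\textbf{4.2.}} The specialization $v=-u$ is computed by coherent Euler characteristics.

\begin{lem}\label{L:chi}
We have $h_U(-u,u)=\widetilde\chi_U(u)$.
\end{lem}

\begin{proof}
For a vector bundle $\mathcal{F}$ put $\lambda_{-q}(\mathcal{F})=\sum_p(-q)^p\bigwedge^p\mathcal{F}$. By definition, $(-u)^{n_U}h_U(-u,u)$ is the trace of $a$ on $\chi(X_U,\lambda_{-q}\Omega_{X_U})$, taken at $q=u^2$.

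The variety $X_U$ is the zero locus of the section defined by $s$ of the bundle $\mathcal{N}=H\times^{P_U}(V/U)$. This section is $A$-invariant, and it is transverse by Lemma~\ref{L:smooth}. The conormal sequence and the Koszul resolution give an equality of power series in $q$, with coefficients in the representation ring of $A$:
$$\chi(X_U,\lambda_{-q}\Omega_{X_U})=\chi\big(H/P_U,\;\lambda_{-q}(\Omega_{H/P_U})\otimes\lambda_{-1}(\mathcal{N}^*)\otimes\lambda_{-q}(\mathcal{N}^*)^{-1}\big).$$
If $X_U$ is empty, the Koszul complex is exact and both sides vanish. The coefficients on the right are virtual representations of $H$. By the Atiyah--Bott fixed point formula, their characters are given by \eqref{E:chi}.
\end{proof}

\section{Computation of the Hodge polynomials}

\paragraph{\textbf{5.1.}} From now on we identify $M$ with $\K\otimes\Q$ by Corollary~\ref{C:M}.

\begin{proof}[Proof of Theorem~\ref{T:1}]
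Property i) holds because $[K_U]$ is fixed by the involution and the $\mathbf{h}(b)$ do not depend on $v$. Property ii) is Lemma~\ref{L:chi}. For iii), write $f=\sum_Uc_U[U]=\sum_bf_b\,b$. Then $\sum_Uc_Uh_U=\sum_bf_b\,\mathbf{h}(b)$ has order at least $\min_b\ord(f_b)$, and we conclude by \eqref{E:ord}.

Let $(h'_U)$ be another family satisfying i)--iii). By iii), the linear form $[U]\mapsto h'_U$ vanishes on the radical, so it defines a linear form $\mathbf{h}'$ on $M$. Let $b\in\B$, and write $b=\sum_Uc_U[U]$ with $c_U\in\Lambda$. By i), $\mathbf{h}'(b)$ is invariant under $v\mapsto v^{-1}$. By iii) and \eqref{E:ortho}, it contains no negative power of $v$. Hence it does not depend on $v$, and we may compute it at $v=-u$. By ii),
$$\mathbf{h}'(b)=\sum_Uc_U(-u)\,\widetilde\chi_U(u).$$
The same formula holds for $\mathbf{h}(b)$, so $\mathbf{h}'=\mathbf{h}$.
\end{proof}

\paragraph{\textbf{5.2.}} Let $M_0$ be the $\Q$-span of $\B$, with the scalar product for which $\B$ is orthonormal. Let $f=\sum_bf_b\,b$ be a nonzero element of $M^+$. By \eqref{E:ord}, $\delta(f)$ is the largest degree of the $f_b$ as polynomials in $v+v^{-1}$. In particular it is a nonnegative integer. Let $\mathrm{lt}(f)\in M_0$ be the coefficient of $v^{-\delta(f)}$ in $f$. By \eqref{E:ortho}, the scalar product of $\mathrm{lt}(f)$ and $\mathrm{lt}(f')$ is the coefficient of $v^{-\delta(f)-\delta(f')}$ in $(f,f')$.

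\begin{proof}[Proof of Theorem~\ref{T:2}]
Each step of the elimination preserves the $\Lambda$-module generated by the list, which is therefore always $M^+$. The rational matrix considered in a step is the Gram matrix of the vectors $\mathrm{lt}(f_i)$. If $(\kappa_i)$ lies in its kernel, then $\sum_i\kappa_i\,\mathrm{lt}(f_i)=0$. So the element \eqref{E:step} is zero or satisfies $\delta<\delta_j$. The nonnegative integer $\sum_i(\delta_i+1)$ decreases at each step, and the process stops.

For the final list, the vectors $\mathrm{lt}(f_i)$ are linearly independent. Hence, for $c_i\in\Lambda$ not all zero,
$$\delta\Big(\sum_ic_if_i\Big)=\max_{i:\,c_i\neq0}\,(\deg c_i+\delta_i).$$
Every $b\in\B$ lies in $M^+$ and has $\delta(b)=0$. It is thus a $\Q$-linear combination of those $f_i$ for which $\delta_i=0$. These $f_i$ lie in $M_0$ and are equal to their leading terms, so they form a basis of $M_0$. By the independence of the leading terms, the list contains no other element.

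It follows that $(f_i)$ is a basis of $M$ over $\Q[v^{\pm1}]$. Its Gram matrix $C\,\Gamma\,{}^tC$ is invertible over $\Q(v)$. The coordinates of the $[U]$ in this basis are the rows of $\Gamma\,{}^tC\,(C\,\Gamma\,{}^tC)^{-1}$. Finally, since $f_i\in M_0$, the element $\mathbf{h}(f_i)=\sum_UC_{i,U}(v)h_U(v,u)$ does not depend on $v$ (Proposition~\ref{P:stalk}). Setting $v=-u$ and using Lemma~\ref{L:chi}, we get $\mathbf{h}(f_i)=\eta_i$. This proves \eqref{E:main}.
\end{proof}

\section{Affine Springer fibers}

\paragraph{\textbf{6.1.}} We use the notation of Section~1.4. Let $\g(r)$ be the component of degree $r$ of $\g[t^{\pm1}]$ for the grading defined by $x$. Evaluation at $t=1$ identifies $\g(0)$ with $\mathrm{Lie}\,H$ and $\g(\nu)$ with $V$. In this way $H$ becomes a Levi factor of $G_x$.

\begin{lem}\label{L:normal}
An equivalued element $\gamma$ of valuation $\nu$ is $G(F)$-conjugate to an element of $\g_{x,\geq\nu}$ whose image in $\g(\nu)\simeq V$ is regular semisimple.
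\end{lem}

\begin{proof}
Let $d_i$ be the degrees of $G$. The Kostant slice consists of the elements $e_0+\sum_ia_ie_i$, where $e_0$ has height $1$ and $e_i$ has height $1-d_i$. The coordinate $a_i$ extends to an invariant polynomial of degree $d_i$ on $\g$. As $H^1(F,S)=0$ for every torus $S$ over $F$, the element $\gamma$ is $G(F)$-conjugate to $e_0+\sum_ia_i(\gamma)e_i$.

The valuation of $a_i(\gamma)$ is at least $d_i\nu$, so this element lies in $\g_{x,\geq\nu}$. Its image in $V$ is $s=e_0+\sum_i\overline a_ie_i$, where $\overline a_i$ is the coefficient of $t^{d_i\nu}$ in $a_i(\gamma)$. The discriminant is a weighted homogeneous polynomial of degree $|\Phi|$ in the $a_i$. So the discriminant of $s$ is the coefficient of $t^{\nu|\Phi|}$ in that of $\gamma$, which is nonzero.
\end{proof}

\paragraph{\textbf{6.2.}} Fix $z\in W_{\mathrm{aff}}\cdot y$ with $\lambda=z-x$ dominant, and put $U=U(z)$. Let $Q\subset P_U$ be the parabolic subgroup of $H$ with Lie algebra $\g_0^{\lambda\geq0}$. The orbit attached to $z$ is $G_x/(G_x\cap G_z)$, and it projects onto $H/Q$. Let $S_z$ be its intersection with $\Fl_y(\gamma)$. We use the following theorem of Goresky, Kottwitz and MacPherson.

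\begin{theo}[\cite{GKM}, Theorem 0.2 and its proof]\label{T:GKM}
The projection makes $S_z$ an iterated affine space bundle over
$$X'=\{gQ\in H/Q\;|\;g^{-1}s\in U\}.$$
The steps are indexed by the degrees $r>0$. Above $gQ$, the fibers of the step of index $r$ are torsors under the kernel of the surjective map
$$\ad(g^{-1}s):\;\g(r)/\g(r)^{\lambda\geq-r}\longrightarrow\g(r+\nu)/\g(r+\nu)^{\lambda\geq-r-\nu}.$$
\end{theo}

\begin{proof}[Proof of Theorem~\ref{T:3}]
For $r\geq0$, the dimension $N_r$ of $\g(r)/\g(r)^{\lambda\geq-r}$ is the number of affine roots $\beta$ with $\beta(x)=r$ and $\beta(z)<0$. By Theorem~\ref{T:GKM}, the relative dimension of $S_z\to X'$ is
$$k=\sum_{r>0}(N_r-N_{r+\nu})=\sum_{0<r\leq\nu}N_r.$$
The map $X'\to X_U$ is the restriction of the bundle $H/Q\to H/P_U$. By the Leray--Hirsch theorem, and because $a$ acts trivially on $H^*(H/Q)$,
$$E(X';a)=v^{N_0-N_\nu}\,\frac{[W_U]}{[W(z)]}\,h_U.$$
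Now $H^i_c(S_z)\simeq H^{i-2k}(X')(-k)$ is pure of weight $i$, and $2k+N_0-N_\nu=D(z)$. So the term of index $z$ in \eqref{E:affine} is the Hodge polynomial of $H^*_c(S_z)$, weighted by the trace of $a$.

Order the orbits in $\Xi$ by dimension. This filters $\Fl_y(\gamma)\cap\Xi$ by closed subvarieties whose successive differences are the $S_z$. The connecting maps in the associated long exact sequences vanish for reasons of weight, and \eqref{E:affine} follows.

If $\gamma$ is elliptic, then $\Fl_y(\gamma)$ is contained in some $\Xi$. For an orbit outside this $\Xi$ the set $S_z$ is empty, so that $h_{U(z)}=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:1}]
If the $\eta_i$ are constant, then by \eqref{E:main} and \eqref{E:affine} the polynomials $E(\Fl_y(\gamma)\cap\Xi;1)$ do not depend on $u$. This is the first assertion.

Suppose that some $\eta_i=\sum_UC_{i,U}h_U$ is not constant. Then some $h_U$ depends on $u$. Write $U=V^{\lambda\geq c}$. As $X_U$ is not empty, we have $c\leq0$. After decreasing $c$ slightly, we may assume that $c<0$ and that $c$ is not an eigenvalue of $\lambda$. Hence the set of dominant $\lambda'$ with $V^{\lambda'\geq-1}=U$ contains an open ball.

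For $\nu$ large, the dilate of this ball by $\nu$ meets $W_{\mathrm{aff}}\cdot y-x$, whatever $y$ is. So $U=U(z)$ for some $z$. All the terms of \eqref{E:affine} have nonnegative coefficients. The sum therefore depends on $u$ as soon as $\Xi$ contains the orbit of $z$.
\end{proof}

\section{Extensions and limits}

\paragraph{\textbf{7.1.}} In Theorems~\ref{T:1} and \ref{T:2} the automorphism $\theta$ may be outer. They therefore also apply to the Hessenberg varieties which arise in \cite{OY} from quasi-split groups over $F$.

\vspace{.1in}

\paragraph{\textbf{7.2.}} We prove nothing about elements which are not equivalued. For these, the reduction in \cite{Ts} leads to fibers of the maps $\pi_U$ over elements whose semisimple part is not regular. Such fibers may be singular, and neither Proposition~\ref{P:stalk} nor Lemma~\ref{L:chi} applies to them.

\end{document}
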